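\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmm}{Theorem}
\newtheorem*{qst}{Question}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\osc}{osc}

\title{Heat flow, integrable gradients, and bi-Lipschitz transport maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a transport version of the Aida--Shigekawa perturbation theorem. If $e^{\lambda|\nabla H|^2}$ is integrable for the standard Gaussian $\gamma$, with $\lambda$ above a universal threshold, then $e^{-H}\gamma$ is the image of $\gamma$ under a bi-Lipschitz map with dimension-free constants. No pointwise bound on $H$ or on its derivatives is assumed. As a consequence, a probability measure becomes a bi-Lipschitz image of the Gaussian in finite time along the heat flow if and only if it is subgaussian, again with dimension-free bounds. The map is built from non-gradient solutions of the Gaussian divergence equation. We also show that the Brenier map need not be Lipschitz under the same assumption, even for a mixture of two Gaussians in the plane.
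\end{abstract}

\section{Introduction}

Let $d\ge1$, let $\gamma_t$ be the centred Gaussian measure on $\R^d$ with covariance $tI_d$, and set $\gamma=\gamma_1$. The heat flow started at a probability measure $\mu$ is the curve $t\mapsto\mu*\gamma_t$. A homeomorphism $T$ of $\R^d$ is \emph{$\Lambda$-bi-Lipschitz} if both $T$ and $T^{-1}$ are $\Lambda$-Lipschitz.

If $\mu=T\#\gamma$ and $T$ is $\Lambda$-Lipschitz, then $\mu$ inherits from $\gamma$ the logarithmic Sobolev and Gaussian isoperimetric inequalities, as well as lower bounds on all the eigenvalues of its diffusion operator \cite{Mil}, with a loss depending only on $\Lambda$. For a bi-Lipschitz map the comparison goes both ways. One therefore looks for conditions on $\mu$ giving a bound on $\Lambda$ that is independent of $d$. The known ones fall broadly into three groups.

\noindent\emph{(1).} Strong log-concavity \cite{Caf,KM}.\\
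\emph{(2).} Bounded support, combined with semi-log-concavity or with a Gaussian convolution \cite{MS}.\\
\emph{(3).} Perturbations of \emph{(1)} which obey a uniform estimate in space, such as a Lipschitz or H\"older bound on the logarithm of the density \cite{FMS,BP,CCE,Stp,Gw}.

\noindent In each case the hypothesis is a pointwise one, and the transport is either the Brenier map or the flow of a diffusion.

\subsection{Perturbations with an integrable gradient}

Our starting point is the following result of Brigati and Pedrotti, which sharpens an estimate of Fathi, Mikulincer and Shenfeld \cite{FMS}.

\begin{thmm}[\cite{BP}, Theorem 1.4]
Let $\mu=e^{-(V+H)}$ be a probability density, where $V-\frac\alpha2|x|^2$ is convex, $\alpha>0$, and $H$ is $L$-Lipschitz. Then $\mu$ is the image of $\gamma$ under a map with Lipschitz constant at most $\frac1{\sqrt\alpha}\exp\big(\frac{L^2}{2\alpha}+\frac{2L}{\sqrt\alpha}\big)$.
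\end{thmm}

Gw\'o\'zd\'z \cite{Gw} has since obtained dimension-free bounds for the Brenier map under Lipschitz perturbations, two-sided in the Gaussian case, and so settled a conjecture from \cite{FMS}.

For the logarithmic Sobolev inequality much less is required of $H$. By a classical theorem of Aida and Shigekawa \cite{AS}, the inequality survives the perturbation $e^{-H}$ whenever $e^{\lambda|\nabla H|^2}$ is integrable for a large enough $\lambda$. The results above explain by transport only the case $\lambda=\infty$.

\begin{qst}
Does the Aida--Shigekawa condition imply the existence of a Lipschitz transport map, with a constant independent of the dimension?
\end{qst}

Our main result answers this positively.

\begin{thm}\label{thm:main}
There are universal constants $\lambda_0\ge2$ and $C$ with the following property. Let $\mu=e^{-H}\gamma$ be a probability measure on $\R^d$, with $H\in W^{1,1}_{\rm loc}(\R^d)$. Suppose that, for some $\lambda\ge\lambda_0$ and $K\ge2$,
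\begin{equation}\label{AS}
\int e^{\lambda|\nabla H|^2}\,d\gamma\le K,
\end{equation}
and set $L=\sqrt{(\log K)/\lambda}$. Then $\mu=T\#\gamma$ for an $e^{C(L+L^2)}$-bi-Lipschitz map $T\colon\R^d\to\R^d$.
\end{thm}

\begin{remark}
If $H$ is Lipschitz, we may let $\lambda\to\infty$, and $L$ tends to $\Lip(H)$. The example $H=-L|x|+\text{const}$ in dimension one (see \cite{FMS,Gw}) then shows that the order $L^2$ in the exponent is optimal. A threshold on $\lambda$ is also necessary: for $d=1$ and $H=|x|-x^2/2+\text{const}$, the integral in \eqref{AS} is finite for every $\lambda<1/2$, but $\mu$ has exponential tails. We do not determine the best value of $\lambda_0$.
\end{remark}

The Gaussian reference measure can be replaced by any of its Lipschitz images. In particular, up to universal constants in the exponent, the theorem of \cite{BP} holds with the supremum of $|\nabla H|$ replaced by an exponential average.

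\begin{cor}\label{cor:slc}
Let $\nu=e^{-V}$ and $\mu=e^{-(V+H)}$ be probability densities, with $V-\frac\alpha2|x|^2$ convex, $\alpha>0$, and $H$ locally Lipschitz. If $\int e^{\lambda|\nabla H|^2/\alpha}d\nu\le K$, with $\lambda,K,L$ as in Theorem \ref{thm:main}, then $\mu$ is the image of $\gamma$ under an $\alpha^{-1/2}e^{C(L+L^2)}$-Lipschitz map.
\end{cor}

\subsection{Application to the heat flow}

A measure $\mu$ is \emph{subgaussian} if, for some $\epsilon>0$ and $K\ge2$,
\begin{equation}\label{subg}
\int e^{\epsilon|x|^2}\,d\mu\le K.
\end{equation}
In this case $\mu*\gamma_t$ satisfies a logarithmic Sobolev inequality for large $t$ \cite{WW}, with a dimension-free constant by the work of Chen, Chewi and Niles-Weed \cite{CCN}. Brigati and Pedrotti asked whether $\mu*\gamma_t$ eventually becomes log-concave. They showed that no tail condition can ensure this, and that $\nabla^2\log(\mu*\gamma_t)$ may be unbounded above for every $t$ \cite[Theorem 1.1]{BP}. Their route to Lipschitz maps, through log-Hessian bounds, is thus closed for subgaussian data. The maps exist nonetheless.

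\begin{thm}\label{thm:heat}
If $\mu$ satisfies \eqref{subg} and $t\ge2\lambda_0/\epsilon$, then $\mu*\gamma_t$ is the image of $\gamma_t$ under an $e^{C(L+L^2)}$-bi-Lipschitz map, where $L^2=2(\log K)/(\epsilon t)$. Conversely, if $\mu*\gamma_t$ is a Lipschitz image of $\gamma$ for some $t>0$, then $\mu$ is subgaussian.
\end{thm}

The waiting time depends only on $\epsilon$, and the distortion tends to $1$ as $t\to\infty$, uniformly in $d$. The theorem upgrades the inequality of \cite{CCN} to Gaussian isoperimetry and to a two-sided comparison of the whole spectrum with the Gaussian one.

There is a parallel statement for the Ornstein--Uhlenbeck semigroup
\[
Q_tf(x)=\int f\big(e^{-t}x+\sqrt{1-e^{-2t}}\,y\big)\,d\gamma(y),\qquad Q_\infty f=\bar f:=\int f\,d\gamma ,
\]
which can be read as a transport form of hypercontractivity. We write $\alpha_t=e^{2t}-1$.

\begin{cor}\label{cor:Lp}
Let $f\gamma$ be a probability measure with $\int f^p\,d\gamma\le K$, where $1<p\le2\le K$. If $(p-1)\alpha_t\ge4\lambda_0$, then $(Q_tf)\gamma$ is the image of $\gamma$ under an $e^{C(L+L^2)}$-bi-Lipschitz map, where $L^2=8(\log K)/((p-1)^2\alpha_t)$.
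\end{cor}

\subsection{The Brenier map and the divergence equation}

The optimal transport map cannot be used to prove Theorem \ref{thm:main}.

\begin{thm}\label{thm:neg}
For $0<\eps<1$, let $\mu\propto\cosh(\eps x_1x_2)\,\gamma$ on $\R^2$. Then \eqref{AS} holds with $K=2$ and $\lambda=1/(4\eps^2)$, but the Brenier map from $\gamma$ to $\mu$ is not Lipschitz.
\end{thm}

Our construction rests instead on a linear result. Let $\delta v=x\cdot v-\nabla\cdot v$ be the Gaussian divergence, and let $\cC$ be the class of compactly supported Lipschitz functions on $\R^d$.

\begin{thm}\label{thm:div}
There is a universal constant $C_*$ such that, for every $h\in\cC$ with $\int e^{|\nabla h|^2}d\gamma\le2$, the equation $\delta v=h-\bar h$ has a $C_*$-Lipschitz solution $v\colon\R^d\to\R^d$.
\end{thm}

The idea is as follows. Where $|\nabla h|\approx R\gg1$, the usual gradient solution may have a derivative of size $R$. Such a region has measure at most about $e^{-R^2}$. If it resembles a half-space, it carries a Lipschitz field $u$ with $|u|\approx R$ and $\delta u\approx R^2$. Moving mass along the trajectories of $u$ gives a solution $v\approx hu/R^2$, whose derivative is of order one. A general set of small measure can be thin at many scales, so we split $h$ according to the time at which the semigroup loses sight of its large gradients, and use one field $u$ for each time scale.

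The proof borrows several known devices: the Maurey--Pisier rotation \cite{Pis}, the log-Harnack inequality \cite{Wang}, Lasry--Lions regularisation \cite{LL}, and the use of the semigroup to obtain Lipschitz truncations, due to Ambrosio, Bru\`e and Trevisan \cite{ABT}. The passage from Theorem \ref{thm:div} to Theorem \ref{thm:main} is a variant of the Dacorogna--Moser method \cite{DM} (see \cite{CP} for a version on $\R^d$). That a non-gradient solution of a divergence equation, depending nonlinearly on the datum, can be better than the gradient one is familiar from the work of Bourgain and Brezis \cite{BB}.

\subsection{Structure of the paper}

Section \ref{sec2} constructs smooth majorants for $|\nabla h|^2$ at every scale, together with Lipschitz truncations of $h$. Theorem \ref{thm:div} is proved in Section \ref{sec3} and Theorem \ref{thm:main} in Section \ref{sec4}. The applications are derived in Subsection \ref{sec41}, and Section \ref{sec5} contains the proof of Theorem \ref{thm:neg}. Throughout, $C$ denotes a universal constant which may change from line to line.

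\section{Majorants and Lipschitz truncations}\label{sec2}

The generator of $Q_t$ is $\cL=\Delta-x\cdot\nabla=-\delta\nabla$. We use the commutation rule $\nabla Q_t=e^{-t}Q_t\nabla$ and, for bounded $f$, the standard inequalities
\begin{equation}\label{OU}
\nabla^2\log Q_te^f\succcurlyeq-\frac1{\alpha_t}I_d,
\qquad
Q_tf(x)\le\log Q_te^f(y)+\frac{|x-y|^2}{2\alpha_t}.
\end{equation}
The first one expresses the convexity of a log-Laplace transform. The second is the Gibbs variational inequality, the last term being the relative entropy of the two Gaussian kernels. We also recall that
\begin{equation}\label{sqrt}
\psi\ge0,\quad\|\nabla^2\psi\|\le\Lambda\quad\Longrightarrow\quad|\nabla\psi|^2\le2\Lambda\psi ,
\end{equation}
where $\|\nabla^2\psi\|\le\Lambda$ means that $\nabla\psi$ is $\Lambda$-Lipschitz.

In this section we fix $h\in\cC$ and $K\ge2$ such that $\int e^{|\nabla h|^2}d\gamma\le K$. The first lemma provides a single function controlling the variation of $Q_th$ in space and in time.

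\begin{lem}\label{lem:f}
There is a bounded Borel function $f\ge1$ such that $\int e^{2f}d\gamma\le CK$,
\[
|\nabla h|^2\le4f\ \text{ a.e.},\qquad\text{and}\qquad|h-Q_th|\le C\min\{\sqrt t,1\}\,f\quad\text{for }0<t\le\infty .
\]
\end{lem}

\begin{proof}
Define $\theta(t)\in(0,\pi/2]$ by $\cos\theta(t)=e^{-t}$, so that $\theta(t)\le C\min\{\sqrt t,1\}$, and put
\[
D=\sup_{0<t\le\infty}\frac{|h-Q_th|}{\theta(t)},\qquad f=1+\frac{|\nabla h|^2+D}{4}.
\]
The two pointwise bounds are then clear. The rotations
\[
(x_\theta,y_\theta)=(x\cos\theta+y\sin\theta,\,-x\sin\theta+y\cos\theta)
\]
preserve $\gamma\otimes\gamma$. For $G\ge0$ on $\R^{2d}$, let
\[
G^*(x,y)=\sup_{0<\theta\le\pi/2}\frac1\theta\int_0^\theta G(x_\varphi,y_\varphi)\,d\varphi .
\]
The Hardy--Littlewood inequality on each orbit gives $\|G^*\|_2\le C\|G\|_2$ in $L^2(\gamma\otimes\gamma)$. Take $G=|\nabla h(x)\cdot y|$. Differentiating $h(x_\theta)$ shows that $D(x)\le\int G^*(x,y)\,d\gamma(y)$ for a.e.\ $x$. By Jensen's inequality, used twice,
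\[
\int e^Dd\gamma\le\big\|(e^{G/2})^*\big\|_2^2\le C\iint e^G\,d\gamma\,d\gamma\le C\int e^{|\nabla h|^2/2}d\gamma\le CK .
\]
The bound on $\int e^{2f}d\gamma$ follows by Cauchy--Schwarz.

Finally, $D$ is bounded. Let $h$ be supported in $B(0,R)$. If $\varphi\le\pi/3$ and $|x_\varphi|\le R$, then $|y_\varphi|\le2R+3|y|$, which handles $\theta(t)\le\pi/3$. For larger angles it suffices that $h$ is bounded.
\end{proof}

The supremum of $f$ will only serve to justify convergence, and never enters a constant. Next we regularise the logarithm of the semigroup, setting for $t>0$
\[
U_t(x)=\inf_{y\in\R^d}\Big\{\log Q_te^f(y)+\frac{|x-y|^2}{\alpha_t}\Big\}.
\]

\begin{lem}\label{lem:U}
For all $s,t>0$ we have
\[
Q_tf\le U_t\le\log Q_te^f,\qquad\|\nabla^2U_t\|\le1/t,\qquad Q_sU_t\le U_{s+t}.
\]
\end{lem}

\begin{proof}
Write $W_t=\log Q_te^f$. The first claim follows from \eqref{OU} and from the choice $y=x$. The function $U_t-|x|^2/\alpha_t$ is an infimum of affine functions, hence concave. Moreover
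\[
U_t(x)+\frac{|x|^2}{\alpha_t}=\inf_y\Big\{W_t(y)+\frac{|y|^2}{2\alpha_t}+\frac{|2x-y|^2}{2\alpha_t}\Big\}
\]
is convex, since by \eqref{OU} the expression in braces is jointly convex. Thus $\|\nabla^2U_t\|\le2/\alpha_t\le1/t$.

For any $z$ we have $U_t\le W_t(\cdot+e^{-s}z)+e^{-2s}|z|^2/\alpha_t$. Applying $Q_s$ and then \eqref{OU}, we get for all $y,z$
\[
Q_sU_t(x)\le Q_sW_t(x+z)+\frac{|z|^2}{e^{2s}\alpha_t}\le W_{s+t}(y)+\frac{|x+z-y|^2}{\alpha_s}+\frac{|z|^2}{e^{2s}\alpha_t}.
\]
Since $\alpha_s+e^{2s}\alpha_t=\alpha_{s+t}$, the minimum over $z$ of the last two terms is $|x-y|^2/\alpha_{s+t}$. It remains to minimise over $y$.
\end{proof}

We pass to the discrete scales $t_j=4^{-j}$, $j\ge-1$. Let $(\xi_i)_{i\ge0}$ be independent exponential variables of mean one. For $j\ge0$ put
\[
R_j=\E\,Q_{t_j\xi_j}=(1-t_j\cL)^{-1},\qquad S_j=\sum_{i>j}t_i\xi_i,\qquad h_j=\E\,Q_{S_j}h,
\]
and let $h_{-1}=\bar h$. Our majorants are
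\[
\psi_j=\E\,U_{S_j}\quad(j\ge1),\qquad\psi_0=\sum_{m\ge0}2^{-m}R_0^m\,\E\,U_{S_0}.
\]

\begin{lem}\label{lem:psi}
Let $F=\sup_{t>0}Q_te^f$. For all $j\ge0$:
\begin{enumerate}
\item[(a)] $1\le\psi_j\le2\log F$, and $\bar\psi_0\le C\log K$;
\item[(b)] $\|\nabla^2\psi_j\|\le32/t_j$, so that $\sqrt{\psi_j}$ is $4/\sqrt{t_j}$-Lipschitz;
\item[(c)] $R_j\psi_j\le\psi_{j-1}$ if $j\ge1$, and $R_0\psi_0\le2\psi_0$;
\item[(d)] $|\nabla h_j|^2\le4\psi_j$, and $|h_j-h_i|\le C\sqrt{t_i}\,\psi_j$ for $-1\le i\le j$.
\end{enumerate}
Moreover, $h_j\to h$ uniformly.
\end{lem}

\begin{proof}
By Lemma \ref{lem:U} we have $1\le Q_sU_t\le\log F$ and $\bar U_t\le\log\int e^fd\gamma$, which gives (a). For (b), note that $S_j\ge t_{j+2}(\xi_{j+1}+\xi_{j+2})$, so that $\E[1/S_j]\le16/t_j$. The operator $R_0$ preserves Hessian bounds, and the Lipschitz bound is \eqref{sqrt}. The first part of (c) follows from $Q_sU_t\le U_{s+t}$ and $S_{j-1}=t_j\xi_j+S_j$. The second is read off the series defining $\psi_0$.

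For (d) we use that $\E\,Q_{S_j}f\le\psi_j$. By Jensen's inequality, $|\nabla h_j|^2\le\E\,Q_{S_j}|\nabla h|^2\le4\psi_j$. With the convention $S_{-1}=\infty$, we have
\[
h_j-h_i=\E\,Q_{S_j}\big(h-Q_{S_i-S_j}h\big).
\]
Here $S_i-S_j$ is independent of $S_j$, and $\E\min\{\sqrt{S_i-S_j},1\}\le\sqrt{t_i}$. So Lemma \ref{lem:f} gives the second bound in (d). In the same way $|h-h_j|\le C\sqrt{t_j}\sup f$.
\end{proof}

We shall use a running maximum of the $\psi_j$, with weights that slightly favour the coarser scales:
\begin{equation}\label{Psi}
\Psi_{-1}=4\bar\psi_0,\qquad\Psi_j=\max\{\Psi_{j-1},\,\omega_j\psi_j\},\qquad\omega_j=\frac{j+2}{j+1}\in(1,2].
\end{equation}
By Lemma \ref{lem:psi}(b), the function $\sqrt{\Psi_j}$ is $C/\sqrt{t_j}$-Lipschitz. Set $r_0=\sqrt{\Psi_{-1}}\le C\sqrt{\log K}$.

\begin{lem}\label{lem:trunc}
There is a universal $A\ge1$ such that, for every $r\ge r_0$, there is a bounded $Ar$-Lipschitz function $h^r$ with
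\begin{equation}\label{trunc}
|h^r(x)-h_j(x)|\le Ar^2\sqrt{t_j}\qquad\text{whenever }j\ge-1\text{ and }\Psi_j(x)\le r^2 .
\end{equation}
Moreover $\gamma(h^r\ne h)\le CKe^{-r^2/2}$.
\end{lem}

\begin{proof}
Call a pair $(x,j)$ admissible if $\Psi_j(x)\le r^2$. We claim that any two admissible pairs satisfy
\begin{equation}\label{two}
|h_j(x)-h_i(y)|\le Ar|x-y|+Ar^2\big(\sqrt{t_i}+\sqrt{t_j}\big).
\end{equation}
Let $m$ be the largest index in $\{0,\dots,\min\{i,j\}\}$ with $r\sqrt{t_m}\ge|x-y|$, and let $m=-1$ if there is none. Either $m=\min\{i,j\}$ or $r\sqrt{t_{m+1}}<|x-y|$. In both cases
\[
r^2\sqrt{t_m}\le2r|x-y|+r^2\big(\sqrt{t_i}+\sqrt{t_j}\big).
\]
By Lemma \ref{lem:psi}(d), both $|h_j(x)-h_m(x)|$ and $|h_i(y)-h_m(y)|$ are at most $Cr^2\sqrt{t_m}$. If $m\ge0$, then $\sqrt{\psi_m}\le r+4|x-y|/\sqrt{t_m}\le5r$ on the segment $[x,y]$, whence $|h_m(x)-h_m(y)|\le10r|x-y|$. If $m=-1$, then $h_m$ is constant. This proves \eqref{two}.

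Now define
\[
h^r(x)=\inf\big\{h_i(y)+Ar|x-y|+Ar^2\sqrt{t_i}\ :\ (y,i)\text{ admissible}\big\}.
\]
The upper bound in \eqref{trunc} comes from the choice $(y,i)=(x,j)$, and the lower bound from \eqref{two}. Every pair $(x,-1)$ is admissible, so $h^r$ is bounded, and it is $Ar$-Lipschitz by construction.

Letting $j\to\infty$ in \eqref{trunc}, we find $h^r=h$ on $\{\sup_j\Psi_j\le r^2\}$. Outside this set $\log F>r^2/4$, by Lemma \ref{lem:psi}(a). Stein's maximal theorem for symmetric Markov semigroups \cite[Chapter III]{Stein} gives $\int F^2d\gamma\le C\int e^{2f}d\gamma\le CK$, and Markov's inequality concludes.
\end{proof}

\section{The divergence equation: proof of Theorem \ref{thm:div}}\label{sec3}

We combine two ways of inverting $\delta$. The first is the gradient solution.

\begin{lem}\label{lem:poisson}
Let $k$ be $\beta$-Lipschitz, with $|k|\le a$. Then $v=\int_0^\infty\nabla Q_sk\,ds$ satisfies
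\[
\delta v=k-\bar k,\qquad|v|\le Ca,\qquad\Lip(v)\le C\min\{\beta,\sqrt{a\beta}\}.
\]
\end{lem}

\begin{proof}
We have $\delta v=-\int_0^\infty\cL Q_sk\,ds=k-\bar k$. Put $\tau=1-e^{-2s}$. Differentiating the Gaussian kernel gives $|\nabla Q_sk|\le ae^{-s}\tau^{-1/2}$ and
\[
\|\nabla^2Q_sk\|\le Ce^{-2s}\min\{\beta\tau^{-1/2},a\tau^{-1}\}\le Ce^{-2s}\sqrt{a\beta}\,\tau^{-3/4}.
\]
The claims follow by integrating in $s$.
\end{proof}

The second moves mass along the trajectories of a field whose Gaussian divergence is large. Note that the Lipschitz bounds below do not depend on the size of $\sigma$.

\begin{lem}\label{lem:flow}
Let $M\ge1$ and $t,\eps\in(0,1]$. Let $u$ be an $M$-Lipschitz vector field, and let $\sigma\ge1$, $b$, $g$ be bounded Lipschitz functions such that, almost everywhere,
\begin{gather*}
\delta u=b,\qquad|b|\le\sigma,\qquad|u|\le M\sqrt{t\sigma},\qquad|\nabla\sigma|+|\nabla b|\le M\sqrt{\sigma/t},\\
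|g|\le M\sqrt t\,\sigma,\qquad|\nabla g|\le M\sqrt\sigma,\qquad g=0\ \text{ on }\{b<\eps\sigma\}.
\end{gather*}
Then $g=\delta v+k$, where, for a constant $C_M$ depending only on $M$,
\[
|v|\le\frac{C_M\,t\sqrt\sigma}{\eps},\qquad\Lip(v)\le\frac{C_M\sqrt t}{\eps^2},\qquad|k|\le\frac{C_M\sqrt t}{\eps^3},\qquad\Lip(k)\le\frac{C_M}{\eps^3}.
\]
\end{lem}

\begin{proof}
Let $X_s=X_s(x)$ be the flow of $u$, which is $e^{Ms}$-bi-Lipschitz. The assumptions give
\begin{equation}\label{along}
\Big|\frac{d}{ds}\log\sigma(X_s)\Big|\le M^2,\qquad\Big|\frac{d}{ds}\frac b\sigma(X_s)\Big|\le M^2 .
\end{equation}
Set $B=M+M^2/2$ and $\kappa=B+\max\{b,\eps\sigma/2\}$, and define
\[
w(x)=\int_0^\infty g(X_s)\exp\Big(-\int_0^s\kappa(X_{s'})\,ds'\Big)\,ds .
\]
Differentiation along the flow gives $u\cdot\nabla w=\kappa w-g$. Since $\delta(wu)=bw-u\cdot\nabla w$, we have $g=\delta v+k$ with
\[
v=wu,\qquad k=(\kappa-b)w=Bw+(\eps\sigma/2-b)_+\,w .
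\]

To estimate $w$, we use $z(s)=\int_0^s\sigma(X_{s'})\,ds'$ as the integration variable. The exponential weight is at most $e^{-Bs-\eps z/2}$. By \eqref{along},
\[
\sqrt{\sigma(X_s)}\le e^{M^2s/2}\,\frac{\sigma(X_s)}{\sqrt{\sigma(x)}},
\]
and therefore
\[
\big|\nabla_x\,g(X_s)\big|\le\frac{Me^{Bs}\sigma(X_s)}{\sqrt{\sigma(x)}},\qquad
\Big|\nabla_x\int_0^s\kappa(X_{s'})\,ds'\Big|\le\frac{Me^{Bs}z(s)}{\sqrt{t\,\sigma(x)}}.
\]
Together with $|g(X_s)|\le M\sqrt t\,\sigma(X_s)$, this yields
\begin{equation}\label{w}
|w|\le M\sqrt t\int_{z_0}^\infty e^{-\eps z/2}dz,\qquad|\nabla w|\le\frac{M^2}{\sqrt\sigma}\int_{z_0}^\infty(1+z)e^{-\eps z/2}dz
\end{equation}
almost everywhere, with $z_0=0$. Hence
\begin{equation}\label{w2}
|w|\le C_M\eps^{-1}\sqrt t,\qquad|\nabla w|\le C_M\eps^{-2}\sigma^{-1/2}.
\end{equation}
These give the bounds on $v$, and on the term $Bw$ in $k$.

The other term in $k$ vanishes outside the open set $\Omega=\{b<\eps\sigma/2\}$. Let $x\in\Omega$. By \eqref{along}, the trajectory stays in the open set $\{b<\eps\sigma\}$, where $g=0$, up to the time $s_0=\eps/(2M^2)$. So on $\Omega$ the estimates \eqref{w} hold with
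\[
z_0=z(s_0)\ge s_0e^{-1/2}\sigma(x)\ge\frac{\eps\sigma(x)}{4M^2},
\]
and both bounds in \eqref{w2} gain a factor $\exp(-\eps^2\sigma/(16M^2))$. The function $(\eps\sigma/2-b)_+$ is at most $2\sigma$, and its gradient is at most $M\sqrt{\sigma/t}$. The exponential factor absorbs $\sigma$ at the cost of $C_M\eps^{-2}$, and $\sqrt\sigma$ at the cost of $C_M\eps^{-1}$. The bounds on $k$ follow.
\end{proof}

It remains to cut $h$ into pieces to which Lemma \ref{lem:flow} applies. We keep the notation of Section \ref{sec2}, with $K=2$, so that $r_0\le C$.

\begin{lem}\label{lem:dec}
We have $h=a_{-1}+\sum_{j\ge0}g_j$, with uniform convergence, where all the terms are bounded and Lipschitz, $\Lip(a_{-1})\le C$, and
\[
|g_j|\le C\sqrt{t_j}\,\psi_j,\qquad|\nabla g_j|\le C\sqrt{\psi_j}\ \text{ a.e.},\qquad g_j=0\ \text{ on }\{\omega_j\psi_j\le\Psi_{j-1}\}.
\]
\end{lem}

\begin{proof}
Let $r_n=2^nr_0$. For $\rho\ge r_0$, define $\Gamma(x,\rho)$ to be affine in $\rho$ on each interval $[r_n,r_{n+1}]$, with $\Gamma(x,r_n)=h^{r_{n+1}}(x)$. Then $\Gamma(\cdot,\rho)$ is a convex combination of two truncations whose levels lie in $[\rho,4\rho]$. In particular it is $4A\rho$-Lipschitz, and \eqref{trunc} gives
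\begin{equation}\label{Gam}
|\Gamma(x,\rho)-h_j(x)|\le C\rho^2\sqrt{t_j},\qquad|\partial_\rho\Gamma(x,\rho)|\le C\rho\sqrt{t_j}\qquad\text{if }\rho^2\ge\Psi_j(x).
\end{equation}
For $j\ge-1$ set $a_j(x)=\Gamma\big(x,\sqrt{\Psi_j(x)}\big)$. The $\Psi_j$ are uniformly bounded, so $a_j\to h$ uniformly.

Suppose that $\Psi_j(x)\le\Psi_j(y)$. To compare $a_j(x)$ with $a_j(y)$, we first raise $\rho$ at the point $x$, using \eqref{Gam}, and then move from $x$ to $y$. Since $\sqrt{\Psi_j}$ is $C/\sqrt{t_j}$-Lipschitz,
\[
|a_j(x)-a_j(y)|\le C\sqrt{\Psi_j(y)}\,|x-y| .
\]
Thus $|\nabla a_j|\le C\sqrt{\Psi_j}$, and in particular $\Lip(a_{-1})\le C$.

Let $g_j=a_j-a_{j-1}$. On $\{\omega_j\psi_j\le\Psi_{j-1}\}$ we have $\Psi_j=\Psi_{j-1}$, so there $g_j=0$, and $\nabla g_j=0$ almost everywhere. On the complement $\Psi_j\le2\psi_j$, which gives the gradient bound. Integrating the second inequality in \eqref{Gam}, with the index $j-1$, gives $|g_j|\le C\sqrt{t_{j-1}}\,\Psi_j\le C\sqrt{t_j}\,\psi_j$ there.
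\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:div}]
Define
\[
u_0=\int_0^\infty\nabla Q_s\psi_0\,ds,\quad\phi_0=\bar\psi_0,\qquad\qquad u_j=t_j\nabla R_j\psi_j,\quad\phi_j=R_j\psi_j\quad(j\ge1),
\]
and put $b_j=\psi_j-\phi_j$ and $\sigma_j=\psi_j+\phi_j$. Then $\delta u_j=b_j$ and $|b_j|\le\sigma_j$ for all $j\ge0$. We check the other assumptions of Lemma \ref{lem:flow}, with $t=t_j$ and a universal $M$.

Both $\psi_j$ and $\phi_j$ are nonnegative, with Hessian bounded by $32/t_j$. Hence $\Lip(u_j)\le32$, and \eqref{sqrt} gives $|\nabla\sigma_j|+|\nabla b_j|\le C\sqrt{\sigma_j/t_j}$. It also gives $|u_j|\le8\sqrt{t_j\phi_j}$ for $j\ge1$. For $j=0$ we use Lemma \ref{lem:psi}(c):
\[
|u_0|\le R_0|\nabla\psi_0|\le8\sqrt{R_0\psi_0}\le12\sqrt{\psi_0}.
\]

Consider now a point where $g_j\ne0$, so that $\omega_j\psi_j>\Psi_{j-1}$. If $j=0$, this reads $\psi_0>2\phi_0$. If $j\ge1$, then $\Psi_{j-1}\ge\omega_{j-1}\psi_{j-1}\ge\omega_{j-1}\phi_j$ by Lemma \ref{lem:psi}(c), and so
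\[
\phi_j\le\frac{\omega_j}{\omega_{j-1}}\,\psi_j=\Big(1-\frac1{(j+1)^2}\Big)\psi_j .
\]
In both cases $b_j\ge\eps_j\sigma_j$, with $\eps_j=1/(4(j+1)^2)$.

Lemma \ref{lem:flow} therefore applies and gives $g_j=\delta v_j+k_j$. Lemma \ref{lem:poisson} then gives $k_j-\bar k_j=\delta v_j'$, and
\[
\Lip(v_j+v_j')\le C\eps_j^{-3}\,t_j^{1/4}\le C(j+1)^6\,2^{-j/2}.
\]
The same lemma gives $a_{-1}-\bar a_{-1}=\delta v_{-1}$ with $\Lip(v_{-1})\le C$. As the $\sigma_j$ are uniformly bounded, the series $v=v_{-1}+\sum_{j\ge0}(v_j+v_j')$ converges uniformly, and $\Lip(v)$ is bounded by a universal constant. By Lemma \ref{lem:dec}, $\delta v-h$ is constant. Since $\int\delta v\,d\gamma=0$, the constant is $-\bar h$.
\end{proof}

\section{Bi-Lipschitz transport maps: proof of Theorem \ref{thm:main}}\label{sec4}

When $e^{-H}\in L^1(\gamma)$, we write $\mu_H$ for the probability measure proportional to $e^{-H}\gamma$.

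\paragraph{Preliminaries.} The next lemma lets us restrict to $H\in\cC$.

\begin{lem}\label{lem:approx}
(a) Let $T_n$ be $\Lambda$-bi-Lipschitz maps and $\nu_n$ probability measures such that $\nu_n\to\gamma$ and $T_n\#\nu_n\to\mu$ weakly. Then $\mu=T\#\gamma$ for a $\Lambda$-bi-Lipschitz map $T$.

(b) Let $H\in W^{1,1}_{\rm loc}$ satisfy \eqref{AS} for some $\lambda>0$ and $K\ge2$, and let $e^{-H}\in L^1(\gamma)$. Then there are $H_n\in\cC$ satisfying \eqref{AS} with $(\lambda/4,K)$, such that $\mu_{H_n}\to\mu_H$ weakly.
\end{lem}

\begin{proof}
(a) By tightness, $T_n(0)$ and $T_n^{-1}(0)$ are bounded. Apply the Arzel\`a--Ascoli theorem to $T_n$ and to $T_n^{-1}$.

(b) Let $H^{[m]}=\max\{-m,\min\{H,m\}\}$, and consider $\zeta(x/R)\,Q_sH^{[m]}$, where $0\le\zeta\le1$ is a $1$-Lipschitz cutoff with $\zeta(0)=1$. This function is in $\cC$, and its gradient is at most $Q_s|\nabla H|+m/R$. By Jensen's inequality, the corresponding integral in \eqref{AS}, with $\lambda/4$, is at most $K^{1/2}e^{\lambda m^2/(2R^2)}$. This is at most $K$ for large $R$. Now let $R\to\infty$, then $s\to0$, then $m\to\infty$. The densities converge in $L^1(\gamma)$ by dominated convergence.
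\end{proof}

We also need the Lipschitz case of the theorem, which is known \cite{FMS,BP,Gw}. We include the short argument for a two-sided bound on the heat-flow map of \cite{KM}.

\begin{lem}\label{lem:lip}
If $H$ is $\ell$-Lipschitz, then $\mu_H$ is the image of $\gamma$ under an $e^{\ell+\ell^2/2}$-bi-Lipschitz map.
\end{lem}

\begin{proof}
Put $\tau=1-e^{-2t}$, and let $Z$ have density proportional to $\exp(-H(z)-|z-e^{-t}x|^2/(2\tau))$. Then
\[
\nabla\log Q_te^{-H}(x)=-e^{-t}\,\E\nabla H(Z),\qquad\nabla^2\log Q_te^{-H}(x)=-\frac{e^{-2t}}{\tau}\Cov(\nabla H(Z),Z).
\]
By \cite[Lemma 2.1 and proof of Theorem 1.3]{BP}, an $\ell$-log-Lipschitz perturbation of a Gaussian with covariance $\tau I_d$ has covariance at most $(\ell\tau+\sqrt\tau)^2I_d$. So the velocity field $-\nabla\log Q_te^{-H}$ of the curve of measures $\nu_t\propto(Q_te^{-H})\gamma$ has Lipschitz constant at most $e^{-2t}(\ell^2+\ell/\sqrt\tau)$. The integral of this over $t>0$ is $\ell^2/2+\ell$. Apply Lemma \ref{lem:approx}(a) to the backward flow from $\nu_n$ to $\nu_{1/n}$.
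\end{proof}

\paragraph{Construction of the map.} We follow the curve $(\mu_{sH})_{0\le s\le1}$, composing at each step on the side of the source. In this way every divergence equation is posed for $\gamma$ itself, and the roughness of the intermediate measures plays no role.

\begin{prop}\label{prop:small}
There is a universal $\lambda_1$ such that, if $H$ is bounded and Lipschitz and satisfies \eqref{AS} with $K=2$ and $\lambda\ge\lambda_1$, then $\mu_H$ is the image of $\gamma$ under a $\Lambda$-bi-Lipschitz map with $\Lambda\le\min\{2,e^{C/\sqrt\lambda}\}$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:approx} we may assume that $H\in\cC$. We take $\lambda\ge16$ so large that $a:=4C_*/\sqrt\lambda\le\log2$. The Maurey--Pisier inequality \cite{Pis} states that
\[
\int e^{G-\bar G}d\gamma\le\int e^{\pi^2|\nabla G|^2/8}d\gamma
\]
for Lipschitz $G$. It gives $\int e^{-2s(H-\bar H)}d\gamma\le2$ for $s\in[0,1]$. Since $\int e^{-s(H-\bar H)}d\gamma\ge1$, Cauchy--Schwarz yields
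\begin{equation}\label{mus}
\int e^{\lambda|\nabla H|^2/2}\,d\mu_{sH}\le2,\qquad0\le s\le1 .
\end{equation}

Fix a large integer $N$ and put $\eta=1/N$. For $0\le n\le N$ we construct $e^{an\eta}$-bi-Lipschitz maps $\Phi_n$ such that
\begin{equation}\label{ind}
\Phi_n\#(\rho_n\gamma)=\mu_{n\eta H},\qquad\osc(\log\rho_n)\le2C_H\,n\eta^2 .
\end{equation}
Here $\osc$ is the essential oscillation, and $C_H$ depends on $H$ and $d$ but not on $n$ or $N$. We take $N$ so large that $2C_H\eta\le\log2$, and we start from $\Phi_0=\mathrm{id}$ and $\rho_0=1$.

Given $\Phi_n$, let $h=H\circ\Phi_n\in\cC$. We have $|\nabla h|\le2|\nabla H|\circ\Phi_n$ and $\rho_n\ge1/2$, so \eqref{mus} gives $\int e^{\lambda|\nabla h|^2/8}d\gamma\le4$. Consequently $\int e^{\lambda|\nabla h|^2/16}d\gamma\le2$. Theorem \ref{thm:div} provides an $a$-Lipschitz field $v$ with $\delta v=\bar h-h$. Let $Y_s$ be its flow, and set
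\[
\Phi_{n+1}=\Phi_n\circ Y_\eta .
\]
This map is $e^{a(n+1)\eta}$-bi-Lipschitz.

Since $\int v\,d\gamma=\int x\,\delta v\,d\gamma=-\int\nabla h\,d\gamma$, we have $|v(x)|\le1+\sqrt d+|x|$. The same bound holds at all earlier steps, and the total time is at most one. By Gr\"onwall's lemma, the support of $h$ lies in a ball independent of $n$ and $N$. Thus $|\frac d{ds}h(Y_sx)|\le C_H$ for all $x$ and a.e.\ $s$, which defines $C_H$.

By Liouville's formula, $(Y_\eta^{-1})\#\gamma$ has density $\exp(-\int_0^\eta\delta v(Y_s)\,ds)$ with respect to $\gamma$. Moreover $(\Phi_n^{-1})\#\mu_{(n+1)\eta H}$ is proportional to $e^{-\eta h}\rho_n\gamma$. Therefore the first part of \eqref{ind} holds at step $n+1$ with
\[
\log\rho_{n+1}=\log\rho_n\circ Y_\eta+\int_0^\eta\big(h\circ Y_s-h\circ Y_\eta\big)\,ds+\text{const}.
\]
The integral is at most $C_H\eta^2$ in absolute value, which completes the induction.

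As $N\to\infty$, the probability densities $\rho_N$ converge uniformly to $1$. We conclude by applying Lemma \ref{lem:approx}(a) to the maps $\Phi_N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:approx} we may assume that $H\in\cC$ and $\mu=\mu_H$, at the price of changing the constants. Apply Lemma \ref{lem:trunc} to $h=\sqrt\lambda\,H$, and let $c_0=1/(16A^2)$. The gradient of $h-h^r$ vanishes a.e.\ on $\{h=h^r\}$, and is at most $|\nabla h|+Ar$ elsewhere. By Cauchy--Schwarz,
\[
\int e^{c_0|\nabla(h-h^r)|^2}d\gamma\le1+e^{r^2/8}\,K^{1/2}\,\gamma(h\ne h^r)^{1/2}\le1+CKe^{-r^2/8}.
\]
We can choose $r\ge r_0$ with $r^2\le C\log K$ so that the right-hand side is at most $2$.

Write $H=H_1+H_2$, with $H_1=h^r/\sqrt\lambda$. Then $H_1$ is $CL$-Lipschitz, while $H_2$ is bounded and Lipschitz and satisfies \eqref{AS} with $(c_0\lambda,2)$. Note also that $1/\sqrt\lambda\le CL$, because $K\ge2$. If $\lambda_0$ is large enough, Proposition \ref{prop:small} gives a $\min\{2,e^{CL}\}$-bi-Lipschitz map $\Phi$ with $\Phi\#\gamma=\mu_{H_2}$.

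The function $H_1\circ\Phi$ is $CL$-Lipschitz. By Lemma \ref{lem:lip} there is an $e^{C(L+L^2)}$-bi-Lipschitz map $\Theta$ with $\Theta\#\gamma=\mu_{H_1\circ\Phi}$. Since $\Phi\#\mu_{H_1\circ\Phi}=\mu_{H_1+H_2}$, the map $T=\Phi\circ\Theta$ has the required properties.
\end{proof}

\subsection{Sufficient conditions}\label{sec41}

Each application amounts to a verification of \eqref{AS}.

\begin{proof}[Proof of Corollary \ref{cor:slc}]
By Caffarelli's theorem \cite{Caf}, $\nu=S\#\gamma$ for an $\alpha^{-1/2}$-Lipschitz map $S$. As $\nu$ is absolutely continuous, $|\nabla(H\circ S)|^2\le\alpha^{-1}|\nabla H|^2\circ S$ almost everywhere. Theorem \ref{thm:main} gives $T$ with $T\#\gamma=e^{-H\circ S}\gamma$, and $S\circ T$ pushes $\gamma$ to $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:heat}]
A dilation by $1/\sqrt t$ replaces $(\epsilon,t)$ with $(\epsilon t,1)$, so we may take $t=1$ and $\epsilon\ge2\lambda_0$. Let $X\sim\mu$ and $G\sim\gamma$ be independent. Then $\mu*\gamma=q\gamma$, where
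\[
q(y)=\E\,e^{X\cdot y-|X|^2/2},\qquad\nabla\log q(y)=\E[X\mid X+G=y].
\]
The conditional Jensen inequality gives $\int e^{\epsilon|\nabla\log q|^2}q\,d\gamma\le K$. Also $q(y)\ge\exp(y\cdot\E X-\E|X|^2/2)$, so
\[
\int q^{-1}d\gamma\le e^{\E|X|^2}\le K^{1/\epsilon}\le K .
\]
By Cauchy--Schwarz, $H=-\log q$ satisfies \eqref{AS} with $(\epsilon/2,K)$, and Theorem \ref{thm:main} applies.

Conversely, a Lipschitz image of $\gamma$ is subgaussian, and $\E e^{\epsilon|X|^2}\le\E e^{\epsilon|X+\sqrt tG|^2}$ by Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Lp}]
Let $\pi_x$ be the Gaussian kernel of $Q_t$ at $x$, and let $\rho_x=f\pi_x/Q_tf(x)$. With $\tau=1-e^{-2t}$, the vector $\nabla\log Q_tf(x)$ is $e^{-t}/\tau$ times the difference of the means of $\rho_x$ and $\pi_x$. The squared length of that difference is at most $2\tau$ times the relative entropy. Hence, by Jensen's inequality,
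\[
|\nabla\log Q_tf|^2\le\frac2{\alpha_t}\int\log\frac{d\rho_x}{d\pi_x}\,d\rho_x\le\frac{2}{(p-1)\alpha_t}\log\frac{Q_t(f^p)}{(Q_tf)^p}.
\]
For $\lambda=(p-1)\alpha_t/4$, Cauchy--Schwarz now gives
\[
\int e^{\lambda|\nabla\log Q_tf|^2}d\gamma\le K^{1/2}\,\|Q_tf\|_{-p}^{-p/2}.
\]
Borell's reverse hypercontractive inequality \cite{Bor} states that $\|Q_tf\|_{-p}\ge\|f\|_{1/2}$ when $e^{2t}\ge2(1+p)$, which holds here because $\alpha_t\ge8$. Since $\|f\|_1=1$, H\"older's inequality gives $\|f\|_{1/2}\ge K^{-1/(p-1)}$. So \eqref{AS} holds with $(\lambda,K^{2/(p-1)})$.
\end{proof}

\section{The negative result: proof of Theorem \ref{thm:neg}}\label{sec5}

The measure $\mu$ is the balanced mixture of the two centred Gaussians with potentials $|x|^2/2\pm\eps x_1x_2$. Its density has a valley along each axis, which becomes steeper at infinity. A Lipschitz map can create such a valley by shearing mass along the axis. A gradient map cannot, because the shear accumulates in its potential.

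\begin{proof}[Proof of Theorem \ref{thm:neg}]
We have $|\nabla H|\le\eps|x|$, and $\int_{\R^2}e^{|x|^2/4}d\gamma=2$. This proves the first claim.

Up to a constant, the potential of $\mu$ is $V=|x|^2/2-\log\cosh(\eps x_1x_2)$. The function $e^{\eps|x|^2/2}\cosh(\eps x_1x_2)$ is the average of $e^{\eps(x_1\pm x_2)^2/2}$, hence log-convex. Thus $\nabla^2V\preccurlyeq(1+\eps)I_2$. Caffarelli's theorem \cite{Caf,Kol} says that the Brenier map from a measure whose potential has Hessian at most $\beta I_d$ to $\gamma$ is $\sqrt\beta$-Lipschitz. So the Brenier map $\nabla\varphi$ from $\mu$ to $\gamma$ is Lipschitz.

Suppose that its inverse, the Brenier map from $\gamma$ to $\mu$, is Lipschitz too. Then $\log\det\nabla^2\varphi$ is bounded, and the Monge--Amp\`ere equation gives
\begin{equation}\label{eik}
|\nabla\varphi|^2=2V+O(1)\qquad\text{on }\R^2 .
\end{equation}
By uniqueness of the Brenier map, the convex function $\varphi$ is even in each variable. For $s>0$ it follows that
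\[
\varphi(s,1)\ge\varphi(s,0),\qquad\partial_2\varphi(s,0)=0,\qquad\partial_2\varphi(s,1)=O(1),\qquad\partial_1\varphi(s,\cdot)\ge0 .
\]
Inserting this in \eqref{eik}, we find as $s\to\infty$
\[
\partial_1\varphi(s,0)=\sqrt{s^2+O(1)},\qquad\partial_1\varphi(s,1)=\sqrt{s^2-2\eps s+O(1)} .
\]
The derivative of $s\mapsto\varphi(s,1)-\varphi(s,0)$ therefore tends to $-\eps$. This is impossible for a nonnegative function.
\end{proof}

\end{document}
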